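\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title{Sparse factor of IID clusters:\\ thinness, uniqueness and fixed price}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a Cayley graph carries factor of i.i.d.\ (FIID) percolations of arbitrarily small density with a unique infinite cluster, then the group has fixed price 1. We study what such sparse percolations can look like and when they exist, and prove the following.
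\begin{enumerate}
\item On \emph{every} countable group, an FIID set of density $\delta$ can be cut into finite pieces at relative cost $O(1/\sqrt{\log(1/\delta)})$. Thus sparse FIID clusters are always thin, and the Chifan--Ioana bound on the number of types of clusters has a uniform quantitative form. This was expected to fail on non-exact groups.
\item There is a group with fixed price 1 that has no FIID sparse unique cluster on any of its Cayley graphs.
\item A single Poisson zoo has a unique infinite cluster at \emph{all} intensities on every nonamenable product of two infinite groups, on every cocompact higher rank lattice, and on many other groups.
\end{enumerate}

\medskip
\noindent\textsc{Keywords:} factor of i.i.d., Poisson zoo, hyperfiniteness, measurable cost, F\"ollmer drift, small cancellation

\medskip
\noindent\textsc{AMS MSC 2020:} 60K35, 37A20, 20F06
\end{abstract}

\tableofcontents

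\section{Introduction}

\subsection{Results and questions}

A random subset $\omega$ of a countable group $\Gamma$ is a \textbf{factor of i.i.d.\ (FIID)} if it is an equivariant measurable function of i.i.d.\ labels on $\Gamma$. Its \textbf{density} is $\P(o\in\omega)$, where $o$ is the identity. Following Pete and Rokob \cite{PR}, a Cayley graph has \textbf{FIID sparse unique clusters} if it carries FIID site percolations of arbitrarily small density with exactly one infinite cluster. The property matters because it implies \textbf{fixed price 1}: every free probability measure preserving action of $\Gamma$ has cost 1.

Three matters are left open in \cite[Section 1.2]{PR}. Must sparse FIID clusters be thin, that is, almost hyperfinite? Is having FIID sparse unique clusters strictly stronger than fixed price 1? On which groups can such clusters be produced by independently placed finite sets? We settle the first two, and give a general sufficient condition for the third.

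\begin{theorem}[Sparse implies thin on every group]\label{t.thin}
Let $\Gamma$ be any countable group and $\omega\subseteq\Gamma$ an FIID set of density $\delta\in(0,1)$. There is a partition of $\omega$ into finite parts, FIID jointly with $\omega$, such that for all $x,y\in\Gamma$,
\[
\P\big(x,y\in\omega,\text{ and they lie in different parts}\big)\le \frac{8\delta}{\sqrt{\log(1/\delta)}}\,.
\]
\end{theorem}

The bound does not depend on the group or on the distance between $x$ and $y$. As in \cite{CsMP}, call a unimodular random graph \textbf{$\eta$-non-hyperfinite} if no unimodular removal of vertices that removes the root with probability at most $\eta$ leaves only finite components.

\begin{corollary}\label{c.thin}
On any Cayley graph of degree $d$, a nonempty FIID site percolation whose clusters are $\eta$-non-hyperfinite has density at least $\exp(-64d^2/\eta^2)$. In any FIID site percolation, the $\eta$-non-hyperfinite clusters fall into at most $\exp(64d^2/\eta^2)$ indistinguishability classes.
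\end{corollary}

So the properties (SiT) and (qI) of Cs\'oka, Mester and Pete hold for all finitely generated groups. They asked whether (SiT) fails on non-exact groups, and expected that it does \cite[Question 1.5]{CsMP}; a Poisson zoo of small-scale expanders was proposed in \cite{PR} as a possible counterexample. The corollary shows that there is no counterexample. The distinction between FIIDs and their weak limits is essential, since for weak limits (SiT) does fail on every non-exact group \cite{JMPW}, \cite[Theorem 1.3]{CsMP}.

Theorem~\ref{t.thin} is also the probabilistic input for our second result.

\begin{theorem}[Fixed price 1 without sparse unique clusters]\label{t.price}
For every $\veps\in(0,1/10)$ there is a $C'(1/6)$ group $\Gamma$, generated by three elements $a,b,s$, such that:
\begin{enumerate}
\item[(a)] $\Gamma$ has fixed price 1;
\item[(b)] every connected spanning FIID subgraph of its Cayley graph contains a given $a$-edge or $b$-edge with probability at least $1-3\veps$;
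\item[(c)] no finitely generated Cayley graph of $\Gamma$ has FIID sparse unique clusters.
\end{enumerate}
\end{theorem}

In particular, \cite[Question 1.5(b)]{PR} has a negative answer even if its hypothesis, the vanishing of the first $\ell^2$-Betti number, is strengthened to fixed price 1.

In the other direction, on many groups with fixed price 1 the simplest construction works. In the \textbf{Poisson zoo} with animal measure $\nu$ and intensity $\lambda$, each vertex receives a $\mathsf{Poisson}(\lambda)$ number of independent finite connected sets $H$ with law $\nu$, translated to that vertex, and we look at their union. Say that a Cayley graph has \textbf{immediate uniqueness} if there is a $\nu$ with $\E_\nu|H|<\infty$ for which this union has exactly one infinite cluster for every $\lambda>0$. This implies FIID sparse unique clusters. The example in \cite{PR} is $\mathbb T_d\times\Z^5$.

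\begin{theorem}[Immediate uniqueness]\label{t.zoo}
Every finitely generated Cayley graph of each of the following groups has immediate uniqueness:
\begin{enumerate}
\item[(a)] nonamenable direct products of two infinite groups;
\item[(b)] groups acting properly, cocompactly and isometrically on a symmetric space of noncompact type and rank at least 2;
\item[(c)] nonamenable groups with an infinite finitely generated amenable normal subgroup;
\item[(d)] $\mathrm{SL}_n(\Z)$ for $n\ge3$, mapping class groups of closed orientable surfaces of genus at least 2, and right-angled Artin groups of connected graphs with at least two vertices.
\end{enumerate}
\end{theorem}

The general criteria behind this list are Propositions~\ref{p.touch} and~\ref{p.extend}. We do not characterize the groups with FIID sparse unique clusters. The group in Theorem~\ref{t.price} is infinitely presented, and the following remains open.

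\begin{question}
Does every nonamenable finitely presented group with fixed price 1 have FIID sparse unique clusters, or even immediate uniqueness?
\end{question}

\subsection{Related works}

Chifan and Ioana \cite{CI} proved, using von Neumann algebras, that the non-hyperfinite clusters of an FIID percolation fall into countably many indistinguishability classes. The quantitative version was introduced in \cite{CsMP} and proved there for free groups. Fr\c{a}czyk \cite{Fr} proved it for exact groups, and showed on all groups that sparse FIID sets have approximately the local statistics of finite sets. His \emph{entropy support maps} are the closest precursor of Theorem~\ref{t.thin}: the idea of weighting coordinates by their responsibility for a rare event, in a way that is stable under intersections, is his. We obtain such weights from the F\"ollmer drift \cite{Fo,Le}, which gives a short proof with an explicit rate. Rounding them to a partition whose finite parts have no size bound is what makes exactness unnecessary.

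A group without fixed price was recently constructed in \cite{OAI}. This does not compare fixed price 1 with sparse unique clusters. Closer to Theorem~\ref{t.price}, Bursics, Greb\'ik and Vidny\'anszky \cite{BGV} found generating sets of free groups for which FIID subgraphs do not approximate the cost. Our Subsection~\ref{ss.fill} uses their scheme of slowly completing almost present words. Their groups have cost at least 2 and the obstruction depends on the generators, while here the cost is 1 and part (c) holds for all generators.

Fixed price 1 was proved for higher rank lattices in \cite{FMW} and for products in \cite{Kh}; general criteria appear in \cite{BB,Sl}. FIID sparse unique clusters were obtained from Voronoi percolation for cocompact higher rank lattices with property (T) in \cite{GR}, and for certain products of trees and of symmetric spaces in \cite{DAGKRW}. Our touching condition is a version of the unbounded contact property of \cite{FMW,Kh,BB}. The shapes we use in products are essentially Khezeli's diamonds, and Lemma~\ref{l.product} is in the spirit of \cite{BB,Sl}. What we add is the passage from this property to a single Poisson zoo.

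\subsection{Structure of the paper}

Section~\ref{s.prelim} fixes notation, lists the standard facts we use, and outlines the proofs. Theorem~\ref{t.thin} and its corollary are proved in Section~\ref{s.thin}, Theorem~\ref{t.price} in Section~\ref{s.price}, and Theorem~\ref{t.zoo} in Section~\ref{s.zoo}.

\section{Preliminaries}\label{s.prelim}

\subsection{Factors of i.i.d.\ and cost}

Edges of a Cayley graph join $g$ to $gt$ for generators $t$, and $\Gamma$ acts on the left. The ball of radius $r$ around $o$ is $B_r$. We use the \textbf{mass transport principle} \cite[Section 8.1]{LP}: in an invariant random transport, the expected masses sent and received by $o$ are equal. We also need the following facts on Bernoulli actions.
\begin{itemize}
\item They are mixing. In particular, every infinite subgroup acts ergodically.
\item The representation of $\Gamma$ on mean zero $L^2$ functions embeds in a multiple of the regular representation; see \cite[Section 2]{LN}.
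\item For finitely generated $\Gamma$, the Bernoulli action has the largest cost among all free actions \cite{AW}.
\end{itemize}
The cost of the Bernoulli action is the infimum of the expected number of edges per vertex over all connected FIID graphs on the vertex set $\Gamma$, with edges of any length allowed. Free actions of infinite groups have cost at least 1.

\subsection{Poisson zoos}

It is convenient to forget the roots of the animals. A \textbf{zoo measure} is a $\Gamma$-invariant measure $\mu$ on finite nonempty connected sets with finite \textbf{density} $\mu(\{A: o\in A\})$. The Poisson process of intensity $\lambda\mu$ is, after rescaling $\lambda$, the zoo with $\nu(H)$ proportional to $\mu(\{H\})/|H|$ for $H\ni o$. Finite density means $\E_\nu|H|<\infty$. Let $\mu_{\rm sing}$ give mass 1 to each singleton; its zoo is Bernoulli site percolation with parameter $1-e^{-\lambda}$.

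\begin{lemma}[Sprinkling]\label{l.sprinkle}
Suppose that at least $m$ vertices of a set $A$ are within distance $D$ of a set $A'$. Then Bernoulli$(p)$ site percolation contains a path from $A$ to $A'$, except with probability at most $(1-p^{D+1})^{m/|B_{2D}|}$.
\end{lemma}

\begin{proof}
At least $m/|B_{2D}|$ of these vertices can be chosen at pairwise distances greater than $2D$. Shortest paths from them to $A'$ are disjoint.
\end{proof}

\begin{lemma}[A distinguished cluster is the unique one]\label{l.unique}
Let $\Gamma$ be infinite and $\mu\ge\mu_{\rm sing}$. If one cluster $C$ of the zoo of intensity $\lambda\mu$ can be selected in a way that is jointly FIID with the zoo, then $C$ is the only infinite cluster.
\end{lemma}

\begin{proof}
We have $\theta:=\P(o\in C)>0$, so $C$ is infinite. By mixing, $\P(o,g\in C)\to\theta^2$ as $g\to\infty$. Any two vertices are connected with positive probability, so connection probabilities are bounded away from zero. The covered set is ergodic, and it is insertion tolerant because of the singletons. By Lyons and Schramm \cite[Theorem 4.1]{LySch}, if such a percolation on a Cayley graph has more than one infinite cluster, then the infimum of its connection probabilities is zero.
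\end{proof}

\subsection{Proof strategies}

For Theorem~\ref{t.thin}, we take the labels to be Brownian motions. Conditioning on $x\in\omega$ gives them a drift of norm about $\sqrt{2\log(1/\delta)}$. Conditioning further on an event of conditional probability $q$ changes the drift by about $\sqrt{2\log(1/q)}$. So points that often lie in $\omega$ together have nearly parallel drifts. Each point samples a coordinate according to its drift, and the points that sample the same coordinate form a part.

In Theorem~\ref{t.price}, the cheap connected graphs use edges $\{g,gx\}$ for a very long word $x$. In the Cayley graph, such an edge has to be replaced by a path. Unless almost all $a$- and $b$-edges are present, only a very sparse set of these paths is available. Theorem~\ref{t.thin} then reduces the counting of relators to finite sets, where small cancellation applies.

For Theorem~\ref{t.zoo}, we superpose animals of rapidly growing sizes. Near any given vertex, animals of the same level touch so often that the singletons join them, and each level attaches to the next one.

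\section{Sparse implies thin}\label{s.thin}

\subsection{The drift of an event}

Let $W=(W_g)_{g\in\Gamma}$ be independent standard Brownian motions on $[0,1]$, with their completed filtration $(\mathcal F_t)$. We write $|\cdot|$ for the norm of $\ell^2(\Gamma)$ and $\|\cdot\|$ for that of $L^2([0,1];\ell^2(\Gamma))$. For an event $A\in\mathcal F_1$ with $\P(A)>0$, the martingale representation theorem gives
\[
M^A_t:=\P(A\mid\mathcal F_t)=\P(A)+\int_0^t\langle\phi_u,dW_u\rangle
\]
with an essentially unique predictable $\phi$. On $A$, the continuous nonnegative martingale $M^A$ ends at 1, so it is bounded away from zero. The \textbf{F\"ollmer drift} of $A$ is $h^A:=\phi/M^A$, set to be zero where $M^A=0$.

By Girsanov's theorem for absolutely continuous changes of measure \cite[Theorem III.3.11]{JS}, the process $W^A:=W-\int_0^\cdot h^A_u\,du$ consists of independent Brownian motions under $\P(\,\cdot\mid A)$. Under this measure, It\^o's formula gives
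\begin{equation}\label{e.ito}
d\log M^A_t=\langle h^A_t,dW_t\rangle-\tfrac12|h^A_t|^2\,dt.
\end{equation}

\begin{lemma}\label{l.drift}
If $A'\subseteq A$ and $\P(A')>0$, then
\begin{equation}\label{e.nested}
\E\big[\|h^{A'}-h^A\|^2\,\big|\,A'\big]=2\log\frac{\P(A)}{\P(A')}\,.
\end{equation}
If $\P(A)=e^{-\ell}<1$, then $h^A\ne0$ almost surely on $A$, and
\begin{equation}\label{e.norm}
\E\Big[\big(\|h^A\|-\sqrt{2\ell}\big)^2\,\Big|\,A\Big]\le4.
\end{equation}
\end{lemma}

\begin{proof}
Work under $\P(\,\cdot\mid A')$, and put $N:=M^{A'}/M^A$ and $v:=h^{A'}-h^A$. Subtracting the two instances of \eqref{e.ito} and substituting $dW=dW^{A'}+h^{A'}dt$, we get
\begin{equation}\label{e.ratio}
\log N_t=\log N_0+\int_0^t\langle v_u,dW^{A'}_u\rangle+\frac12\int_0^t|v_u|^2\,du.
\end{equation}
Stop when the last integral reaches $m$, take expectations, and use $N_t\le1$. Letting $m\to\infty$ shows that $\|v\|^2$ has finite mean. Hence the stochastic integral is an $L^2$ martingale, and $N_1=1$ gives \eqref{e.nested}.

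Now apply \eqref{e.ratio} with $A$ as the smaller event and the whole space as the larger one. On $A$ it reads
\[
\|h^A\|^2-2\ell=-2\int_0^1\langle h^A_u,dW^A_u\rangle.
\]
This rules out $h^A=0$. By \eqref{e.nested} and the It\^o isometry, the right-hand side has conditional second moment $8\ell$. Since $(\|h^A\|-\sqrt{2\ell})^2\le(\|h^A\|^2-2\ell)^2/(2\ell)$, we obtain \eqref{e.norm}.
\end{proof}

\subsection{From drifts to finite parts}

\begin{proof}[Proof of Theorem~\ref{t.thin}]
We may realize the label at $g$ as a function of $W_g$. Let $\ell:=\log(1/\delta)$, let $A_x:=\{x\in\omega\}$, and let $h^x$ be the drift of $A_x$. By uniqueness in the martingale representation, we can take all the $h^x$ to be translates of $h^o$. On $A_x$, put $u_x:=h^x/\|h^x\|$.

Fix $x,y$, and let $A':=A_x\cap A_y$ have probability $q\delta$, where we may assume $q>0$. Comparing both $h^x$ and $h^y$ with $h^{A'}$ by \eqref{e.nested},
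\[
\E\big[\ind_{A'}\|h^x-h^y\|\big]\le2q\delta\sqrt{2\log(1/q)}\le2e^{-1/2}\delta.
\]
Also, $\|\sqrt{2\ell}\,u_x-h^x\|=\big|\sqrt{2\ell}-\|h^x\|\big|$, whose integral over $A_x$ is at most $2\delta$ by \eqref{e.norm}. The same holds for $y$. By the triangle inequality,
\begin{equation}\label{e.unit}
\E\big[\ind_{A'}\|u_x-u_y\|\big]\le\frac{(4+2e^{-1/2})\,\delta}{\sqrt{2\ell}}\le\frac{4\delta}{\sqrt\ell}\,.
\end{equation}

For $x\in\omega$, define a probability measure on $\Gamma$ by $p_x(g):=\int_0^1u_x(t,g)^2\,dt$. By Cauchy--Schwarz, the total variation distance $\tau$ between $p_x$ and $p_y$ is at most $\|u_x-u_y\|$.

We sample from all these measures simultaneously, by the coupling of \cite{KT}. Independently of $W$, take a unit rate Poisson process of points $(g,z,t)\in\Gamma\times[0,1]\times[0,\infty)$. Among the points with $z\le p_x(g)$, take the one with the smallest $t$, and let $\pi(x)$ be its first coordinate. The regions $\{(g,z):z\le p_x(g)\}$ and $\{(g,z):z\le p_y(g)\}$ have union of measure $1+\tau$ and intersection of measure $1-\tau$. So, on $A'$,
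\[
\P\big(\pi(x)\ne\pi(y)\,\big|\,W\big)\le1-\frac{1-\tau}{1+\tau}\le2\|u_x-u_y\|.
\]
The map $\pi:\omega\to\Gamma$ is FIID. By mass transport, $\E|\pi^{-1}(g)|=\delta$, so all its fibres are almost surely finite. The nonempty fibres form the required partition, by \eqref{e.unit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.thin}]
Remove every vertex of $\omega$ that has a neighbour in a different part. Only finite components remain. Given $o\in\omega$, the root is removed with probability at most $8d/\sqrt{\log(1/\delta)}$, and this is less than $\eta$ if $\delta<\exp(-64d^2/\eta^2)$. This proves the first claim.

Suppose that invariant properties split the $\eta$-non-hyperfinite clusters into $m$ families of positive density. The unions of these families are disjoint FIID percolations, and the first claim applies to each. Hence $m\exp(-64d^2/\eta^2)\le1$.
\end{proof}

\section{Fixed price 1 without sparse unique clusters}\label{s.price}

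\subsection{The group and its cost}

Fix $\veps\in(0,1/10)$. For each \textbf{level} $n\ge1$, put
\[
k_n:=\lceil10^4\,2^n/\veps^2\rceil,\qquad K_n:=n^{k_n},\qquad M_n:=(K_n+2)k_n.
\]
We drop the index $n$ when the level is fixed. Inductively, choose $L_n=2^{D_n}$ so large that $M_nL_n>2M_{n-1}L_{n-1}$ for $n\ge2$, and
\begin{equation}\label{e.L}
\log(\veps L/100)\ge\big(16(K+2)k^2M^2\big)^2.
\end{equation}
Let $x=x_n$ be a positive word of length $L$ in $a$ and $b$, obtained by cutting open a cyclic de Bruijn sequence of order $D$. Thus each letter occurs $L/2$ times in $x$, and each word of length $d\le D$ occurs at most $2^{-d}L$ times. The relators of level $n$ are
\[
r_j:=\Big(\prod_{i=1}^k s\,x^{M+jk+i}\Big)\,w_j,\qquad j=0,\dots,K+1,
\]
where $w_K=a$, $w_{K+1}=b$, and $w_j$ is empty for $j<K$. Let $\Gamma$ be generated by $a,b,s$, subject to the relators of all levels, and let $G$ be its Cayley graph.

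A \textbf{run} of a relator is a maximal subword without $s$. A relator of level $n$ has $k$ runs, with lengths between $ML$ and $2ML+1$. No two runs in the presentation have the same length. Recall that a piece is a common prefix of two distinct cyclic permutations of relators or their inverses. Since a complete run identifies the relator and the position in it,
\begin{equation}\label{e.piece}
\text{a piece contains at most one letter }s^{\pm1}.
\end{equation}
So a piece in a relator of level $n$ has length at most $5ML$, while the relator has length at least $kML$. Thus the presentation is $C'(1/6)$, and no relator is a proper power.

A closed path in $G$ that reads a relator is a \textbf{relator cycle}. We use two standard facts on $C'(1/6)$ presentations; see \cite[Section V.4]{LS} and \cite[Section 2]{GS}.
\begin{itemize}
\item[(S1)] \emph{Greendlinger's lemma.} Every nontrivial closed walk with a cyclically reduced label has a subpath $u$ that lies on a relator cycle $c$, such that the rest of $c$ consists of at most three pieces.
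\item[(S2)] Relator cycles are simple, and any two of them have empty or connected intersection.
\end{itemize}
By \eqref{e.piece}, the path $u$ in (S1) contains all but at most three of the $s$-edges of $c$, and all but at most four of its runs. In particular, $a$ and $b$ generate a free group of rank two.

\begin{proof}[Proof of Theorem~\ref{t.price}(a)]
Fix a level $n$. Take all the long edges $\{g,gx\}$, and mark each $s$-edge independently with probability $1/n$. The edge $\{g,gs\}$ is the first edge of the $K$ cycles that read $r_0,\dots,r_{K-1}$ from $g$. By (S2) and \eqref{e.piece}, no two of these cycles share another $s$-edge. Call $\{g,gs\}$ bad if each of them has some other $s$-edge that is unmarked. This has probability $(1-n^{1-k})^K\le e^{-n}$.

The long edges, the marked edges and the bad edges together connect the endpoints of every $s$-edge. By the relators $r_K$ and $r_{K+1}$, the elements $s$ and $x$ generate $\Gamma$. So we have a connected FIID graph with at most $1+1/n+e^{-n}$ edges per vertex. The Bernoulli action therefore has cost 1, and so does every free action.
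\end{proof}

\subsection{Counting relator cycles}

In this subsection, the level is fixed. The \textbf{block} at $g$ is the path that reads $x$ from $g$. For a relator cycle $c$, let $\st(c)$ be the set of vertices where the copies of $x$ in the definition of its relator start. Each run contributes between $M$ and $2M$ such vertices.

\begin{lemma}[Finite families overlap little]\label{l.finite}
For any finite family $\mathcal R$ of relator cycles of level $n$,
\[
\Big|\bigcup_{c\in\mathcal R}\st(c)\Big|\ge(k-7)M\,|\mathcal R|.
\]
\end{lemma}

\begin{proof}
Call a run of $c\in\mathcal R$ shared if one of its vertices lies on another cycle of $\mathcal R$. It suffices to show that every nonempty finite family has a cycle with at most 7 shared runs, since we can then remove that cycle and use induction.

Suppose that every cycle has at least 8 shared runs. From any vertex of any $c\in\mathcal R$, we can then walk forwards along $c$ to a vertex of another cycle $c'\in\mathcal R$, crossing at least 2 and at most $k-6$ of the $s$-edges. Indeed, this restriction excludes only 7 runs. Call such a walk a leg, and continue in the same way on $c'$. Since $\mathcal R$ is finite, some pair consisting of a cycle and a starting vertex recurs. This gives a closed walk made of legs, where consecutive legs lie on different cycles. Its label is a positive word, so (S1) provides a subpath $u$ on some relator cycle $c^*$.

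Among any three consecutive $s$-edges of the walk, two belong to the same leg. If $u$ contains two consecutive $s$-edges of a leg, then that leg lies on $c^*$, by \eqref{e.piece}. Hence some leg lies on $c^*$, so $c^*$ has level $n$, and $u$ extends into each of the two neighbouring legs by at most one $s$-edge. Thus $u$ has at most $k-4$ of the $s$-edges of $c^*$. But it must have at least $k-3$, a contradiction.
\end{proof}

From now on, let $e$ be a fixed $a$-edge, and let $p(\omega):=\P(e\in\omega)$ for an FIID bond percolation $\omega$ on $G$. All the arguments apply verbatim to a $b$-edge.

\begin{lemma}[Open blocks are sparse]\label{l.blocks}
If $p(\omega)\le1-\veps$, then the set $X$ of vertices whose block is contained in $\omega$ has density $\delta\le100/(\veps L)$.
\end{lemma}

\begin{proof}
Let $T$ be the incidence matrix between edges and blocks. We first bound its $\ell^2$ operator norm, by a decomposition like the one in Haagerup's inequality \cite{Ha}.

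The $a$- and $b$-edges form disjoint trees. Choose a root in each, and call the vertex of a block nearest to the root its top. An edge of the block has depth $d\ge1$ if it is the $d$th edge counted from the top. In that case, the block contains the path of $d$ edges that starts with this edge and goes towards the root. For $d\le D$, a given path of length $d$ lies in at most $2^{-d}L$ blocks.

Write $T=T_1+\dots+T_{D-1}+T_{\ge D}$ according to depth. In $T_d$, each block has at most 2 edges and each edge has at most $2^{-d}L$ blocks. In $T_{\ge D}$, these numbers are at most $L$ and 1. The Schur test gives
\[
\|T\|\le\sqrt L+\sum_{d\ge1}\sqrt{2\cdot2^{-d}L}\le5\sqrt L.
\]

Let $P$ be the set of the $L/2$ vertices whose blocks contain $e$. The rows of $T$ indexed by $a$-edges form the operator of right convolution with $\ind_P$. So $\sum_{g\in P}g$ has norm at most $5\sqrt L$ in the regular representation, and hence also on mean zero functions of the i.i.d.\ labels. Therefore $Y:=|X\cap P|$ has mean $\delta L/2$ and variance at most $25L\delta$. If $e\notin\omega$, then $Y=0$. For $\delta>0$, Chebyshev's inequality now gives $\veps\le\P(Y=0)\le100/(\delta L)$.
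\end{proof}

The \textbf{intensity} of an invariant random family of relator cycles is the expected number of its members that read their relator starting at $o$.

\begin{proposition}[Open relator cycles are rare]\label{p.rare}
If $p(\omega)\le1-\veps$, then the relator cycles of level $n$ contained in $\omega$ have intensity at most $300/(\veps kML)$.
\end{proposition}

The point is that this bound does not grow with the number $K+2$ of relators.

\begin{proof}
Let $X$ and $\delta$ be as in Lemma~\ref{l.blocks}; we may assume $\delta>0$. Partition $X$ by Theorem~\ref{t.thin}. Every relator cycle $c\subseteq\omega$ of level $n$ has $\st(c)\subseteq X$. By a union bound and \eqref{e.L}, those for which $\st(c)$ meets more than one part have intensity at most
\[
(K+2)\cdot2kM\cdot\frac{8\delta}{\sqrt{\log(1/\delta)}}\le\frac{\delta}{kM}\,.
\]
Let each remaining cycle send mass 1 from its starting point, spread evenly over the part that contains $\st(c)$. The parts are finite, so by Lemma~\ref{l.finite}, each point of $X$ receives at most $1/((k-7)M)\le2/(kM)$. By mass transport, these cycles have intensity at most $2\delta/(kM)$. Adding the two bounds and using Lemma~\ref{l.blocks} finishes the proof.
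\end{proof}

\subsection{The filling process}\label{ss.fill}

Call a relator cycle \textbf{ready} for an edge set $\omega$ if all but at most five of its runs are contained in $\omega$.

\begin{lemma}\label{l.closed}
If a connected spanning subgraph $\omega$ of $G$ contains every cycle that is ready for it, then $\omega=G$.
\end{lemma}

\begin{proof}
Suppose that an edge $f$ is missing, and take a shortest path in $\omega$ between its endpoints. Together with $f$, it forms a simple cycle. Let $u\subset c$ be given by (S1). At most four runs of $c$ are not contained in $u$, and at most one contains $f$. So $c$ is ready, and $c\subseteq\omega$. In particular, $f\notin u$. Replacing $u$ by the rest of $c$ now gives a shorter path in $\omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.price}(b)]
Suppose that $\omega_0$ is a connected spanning FIID subgraph with $p(\omega_0)\le1-3\veps$. Choose $q_n>0$ with
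\[
\sum_nq_n(K_n+2)\cdot3k_nM_nL_n\le\veps.
\]
In each round $t\ge0$, activate each relator cycle of level $n$ independently with probability $q_n$. Let $\omega_{t+1}$ be the union of $\omega_t$ and all the active cycles that are ready for $\omega_t$. Each $\omega_t$ is FIID. Since relators of level $n$ have length at most $3k_nM_nL_n$, we have $p(\omega_{t+1})\le p(\omega_t)+\veps$.

We claim that $p(\omega_t)\le1-2\veps$ for all $t$. If this holds for $t$, then Proposition~\ref{p.rare} applies to $\omega_{t+1}$, which contains every cycle added so far. When a cycle of level $n$ is added for the first time, it brings at most $5(2M_nL_n+1)\le11M_nL_n$ new $a$-edges, and later it brings none. By mass transport,
\[
p(\omega_{t+1})\le p(\omega_0)+\sum_{n\ge1}11M_nL_n\cdot\frac{300}{\veps k_nM_nL_n}\le1-3\veps+\frac\veps3\,,
\]
which proves the claim.

Let $\omega_\infty:=\bigcup_t\omega_t$. Every cycle is active infinitely often, so $\omega_\infty$ contains all the cycles that are ready for it. By Lemma~\ref{l.closed}, $\omega_\infty=G$. This contradicts $p(\omega_\infty)\le1-2\veps$.
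\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.price}(c)]
Suppose that some Cayley graph of $\Gamma$ has FIID sparse unique clusters. Taking a bounded neighbourhood of the infinite cluster, we get nonempty FIID sets $C$ that are connected in $G$ and have arbitrarily small density $\delta$. Keep the edges of $G$ inside $C$, and let every other vertex choose uniformly at random one edge that leads closer to $C$. The result is a connected spanning FIID subgraph with at most $1+3\delta$ edges per vertex. By part (b), it must have at least $2-6\veps>1.4$.
\end{proof}

\section{Poisson zoos with immediate uniqueness}\label{s.zoo}

\subsection{Touching animals}

For finite sets $A$ and $A'$, let $N_D(A,A')$ be the number of vertices of $A$ within distance $D$ of $A'$.

\begin{definition}
A sequence $(\mu_n)$ of zoo measures of density 1 is \textbf{touching} if for every $r$ there is a $D=D(r)$ such that, for every $m$,
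\[
\lim_{n\to\infty}(\mu_n\otimes\mu_n)\big\{(A,A'):\text{both meet }B_r,\ N_D(A,A')<m\big\}=0.
\]
\end{definition}

\begin{proposition}\label{p.touch}
A nonamenable Cayley graph with a touching sequence has immediate uniqueness.
\end{proposition}

\begin{proof}
Let $h>0$ be the vertex Cheeger constant. By mass transport, for all $n$ and $r$,
\begin{equation}\label{e.hit}
\mu_n\{A:A\text{ meets }B_r\}=\int\ind_{\{o\in A\}}\frac{|AB_r|}{|A|}\,d\mu_n(A)\in\big[(1+h)^r,\,|B_r|\big].
\end{equation}
We will take $\mu:=\mu_{\rm sing}+\sum_{k\ge1}2^{-k}\mu_{n_k}$, and say that the animals coming from the $k$th term have level $k$. Choose $r_k\ge1$ with $\exp(-4^{-k}(1+h)^{r_k})\le4^{-k}$. For $\lambda\ge2^{-k}$, a given ball of radius $r_k$ then meets no animal of level $k$ with probability at most $4^{-k}$, whatever $n_k$ is.

Start with $R_1:=2r_1$. Given $R_k$, make the following choices in order.
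\begin{itemize}
\item Choose $m_k$ so that the bound of Lemma~\ref{l.sprinkle} is at most $2^{-k}|B_{R_k}|^{-2}$ for $m=m_k/2$, $p=1-\exp(-2^{-k})$ and $D=\max\{D(R_k),r_{k+1}\}$.
\item Choose $n_k$ so that the pairs that both meet $B_{R_k}$ and have $N_{D(R_k)}<m_k$ have measure at most $2^{-k}$. By \eqref{e.hit}, the animals of size less than $m_k$ that meet $B_{R_k}$ then also have measure at most $2^{-k}$.
\item Choose $R_{k+1}\ge2r_{k+1}$ so that the animals that meet $B_{R_k}$ but are not contained in $B_{R_{k+1}-r_{k+1}}$ have $\mu_{n_k}$-measure at most $2^{-k}$.
\end{itemize}
Fix $\lambda>0$. For all $k$ with $2^{-k}\le\lambda\le2^k$, we claim that each of the following events has probability $1-O(2^{-k})$:
\begin{enumerate}
\item[(i)] all animals of level $k$ that meet $B_{R_k}$ lie in the same cluster;
\item[(ii)] some animal of level $k$ meeting $B_{r_k}$ lies in the same cluster as some animal of level $k+1$ meeting $B_{R_{k+1}}$.
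\end{enumerate}
For (i), the expected number of pairs of such animals is at most $|B_{R_k}|^2$, and the expected number of pairs with $N_{D(R_k)}<m_k$ is at most $2^{-k}$. Each other pair is joined by singletons, except with probability $2^{-k}|B_{R_k}|^{-2}$.

For (ii), with probability $1-O(2^{-k})$ there is an animal $A$ of level $k$ that meets $B_{r_k}$, has at least $m_k$ vertices, and lies in $B_{R_{k+1}-r_{k+1}}$. Condition on level $k$ and fix such an $A$. By Markov's inequality, except with probability $2\cdot4^{-k-1}$, at least half of the vertices of $A$ are within distance $r_{k+1}$ of animals of level $k+1$. These animals meet $B_{R_{k+1}}$. By Lemma~\ref{l.sprinkle}, the singletons join $A$ to one of them, except with probability $2^{-k}$.

By Borel--Cantelli, there is almost surely a cluster $C(o)$ that, for all large $k$, contains every animal of level $k$ meeting $B_{R_k}$. Define $C(g)$ in the same way around each vertex $g$. If $g$ is a neighbour of $o$, then $gB_{r_k}\subseteq B_{R_k}$, so (ii) at $g$ gives $C(g)=C(o)$. Thus $C(g)$ does not depend on $g$, and Lemma~\ref{l.unique} applies.
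\end{proof}

The next statement generalizes the argument of \cite[Section 5]{PR}. Its case $\Lambda=\Gamma$ shows that immediate uniqueness does not depend on the generating set.

\begin{proposition}\label{p.extend}
Let $\Lambda\le\Gamma$ be finitely generated groups. Suppose that $\Gamma$ is generated by $\Lambda$ together with elements $g$ for which $\Lambda\cap g\Lambda g^{-1}$ is infinite. If some Cayley graph of $\Lambda$ has immediate uniqueness, then so does every Cayley graph of $\Gamma$.
\end{proposition}

\begin{proof}
Place independent copies of the given zoo on the cosets $\gamma\Lambda$, and let $C_{\gamma\Lambda}$ be their infinite clusters. Choose $R$ so that the ball $B_R$ of $\Gamma$ contains the generators of $\Lambda$. Replace each animal $A$ by $AB_R$, and add independent singletons of intensity $\lambda$. This is a zoo on $\Gamma$ with finite density, in which each $C_{\gamma\Lambda}$ lies in a single cluster.

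Take $g\notin\Lambda$ as in the statement. For $t\in\Lambda\cap g\Lambda g^{-1}$, the events $\{t\in C_\Lambda,\ tg\in C_{g\Lambda}\}$ are translates of one event of positive probability. By ergodicity of this infinite subgroup, infinitely many of them occur. By Lemma~\ref{l.sprinkle}, the singletons almost surely join $C_\Lambda$ to $C_{g\Lambda}$. By invariance, they join $C_{\gamma\Lambda}$ to $C_{\gamma g\Lambda}$ for every $\gamma$. So a single cluster contains all the $C_{\gamma\Lambda}$, and Lemma~\ref{l.unique} applies.
\end{proof}

\subsection{The examples}

For a finite connected set $F$, the zoo measure $\mu_F:=|F|^{-1}\sum_g\delta_{gF}$ has density 1.

\begin{lemma}\label{l.product}
If $|F_nB_rF_n^{-1}|=o(|F_n|^2)$ for every $r$, then $(\mu_{F_n})$ is touching.
\end{lemma}

\begin{proof}
Write $F=F_n$. Suppose that $gF$ and $gzF$ both meet $B_r$ and that $N_{2r}(F,zF)<m$. Then $z\in FB_{2r}F^{-1}$, and $g\in B_rf^{-1}$ for one of the fewer than $m$ points $f\in F$ within distance $2r$ of $zF$. So these pairs have measure at most $m|B_r|\,|FB_{2r}F^{-1}|/|F|^2$.
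\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.zoo}]
By Proposition~\ref{p.extend}, we may choose the generating set. In cases (a)--(c) the group is nonamenable, so it suffices to find a touching sequence.

\smallskip
\textbf{(c)} Let $N$ be the normal subgroup, and include generators of $N$ among those of $\Gamma$. Take a F\o lner sequence $F_n$ in $N$. Passing to components with the smallest boundary to volume ratio, we may assume that the $F_n$ are connected. Fix $r$ and a set $Q\subset N$ of size $m$. Outside a set of $\mu_{F_n}$-measure tending to 0, an animal that contains some $u\in B_r$ also contains $u(u^{-1}Qu)=Qu$. If $Qu\subseteq A$ and $Qu'\subseteq A'$ with $u,u'\in B_r$, then $N_{2r}(A,A')\ge m$.

\smallskip
\textbf{(b)} Let $\rho\ge2$ be the rank, fix a point $y$ of the symmetric space, and let $F_n:=\{g:\dist(y,gy)\le n\}$. By cocompactness, these sets are connected for a large enough generating set. Balls of radius $n$ in the symmetric space have volume comparable to $n^{(\rho-1)/2}e^{\alpha n}$ for some $\alpha>0$ \cite{Kn}, and hence so does $|F_n|$. Since $F_nB_rF_n^{-1}\subseteq F_{2n+Cr}$ for a constant $C$, the ratio in Lemma~\ref{l.product} is $O(n^{-(\rho-1)/2})$.

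\smallskip
\textbf{(a)} Let $\Gamma=\Gamma_1\times\Gamma_2$, generated by generators of the two factors. By (c), we may assume that both factors are nonamenable. Let $\alpha_1,\alpha_2>0$ be their exponential growth rates. For $g=(g_1,g_2)$, put $\|g\|:=\alpha_1|g_1|+\alpha_2|g_2|$, and let $F_t$ be the connected set $\{g:\|g\|\le t\}$. For $\beta>1$, define
\[
\mu_\beta:=\frac1{Z_1Z_2}\sum_{g\in\Gamma}\int_0^\infty\beta e^{-\beta t}\,\delta_{gF_t}\,dt,
\qquad Z_i:=\sum_{\gamma\in\Gamma_i}e^{-\beta\alpha_i|\gamma|}<\infty.
\]
This measure has density 1. By submultiplicativity, the sphere of radius $j$ in $\Gamma_i$ has at least $e^{\alpha_ij}$ elements. Hence $Z_1,Z_2\to\infty$ as $\beta\downarrow1$.

Fix $r$ and $j$, and let $c:=r\max\{\alpha_1,\alpha_2\}$. If $gF_t$ meets $B_r$, then $t\ge\|g\|-c$. So the animals with centre $g$ that meet $B_r$ have mass at most $e^{\beta c}e^{-\beta\|g\|}/(Z_1Z_2)$. Summing over $g$, those with $\min\{|g_1|,|g_2|\}\le j$ have total mass tending to 0 as $\beta\downarrow1$.

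Take two of the remaining animals that meet $B_r$, say $gF_t$ and $g'F_{t'}$. Let $(\gamma_i)$ be a geodesic from the identity to $g_1$ in $\Gamma_1$, and $(\gamma'_i)$ one from the identity to $g_2'$ in $\Gamma_2$. For $0\le i\le j\min\{1,\alpha_2/\alpha_1\}$, the points $z_i:=(\gamma_i,\gamma'_{\lfloor i\alpha_1/\alpha_2\rfloor})$ are distinct and satisfy
\[
\|g^{-1}z_i\|\le\|g\|\le t+c,\qquad\|g'^{-1}z_i\|\le\|g'\|+\alpha_2\le t'+c+\alpha_2.
\]
So every $z_i$ is within distance $D'$ of both animals, where $D'$ depends only on $r$. Thus $N_{2D'}(gF_t,g'F_{t'})$ is at least the number of these points divided by $|B_{D'}|$, which exceeds any given $m$ for large $j$. Hence $(\mu_{1+1/n})$ is touching.

\smallskip
\textbf{(d)} We first treat $\Z^2$. For $k\ge1$, give mass $2^{-k}k^{-2}$ to every straight segment with $2^{k+2}$ vertices that is horizontal if $k$ is even and vertical if $k$ is odd. The density is $4\sum_kk^{-2}<\infty$. Consider the segments of level $k$ that span $[0,2^k]$ in their own direction and have their other coordinate in $[0,2^{k-1}]$. Their total mass is at least $2^k/k^2$. So for any $\lambda>0$, such a segment is almost surely present for all large $k$. Segments of consecutive levels cross, so there is an infinite cluster. After adding singletons, it is unique by the Burton--Keane theorem \cite[Theorem 7.9]{LP}.

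Each group in (d) is generated by a finite sequence of elements of infinite order in which consecutive elements commute and the first two generate $\Z^2$. Indeed, one can use elementary matrices, Dehn twists and the vertex generators, respectively, allowing repetitions. Now add these elements one at a time, using Proposition~\ref{p.extend}.
\end{proof}

\end{document}
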